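\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\con}{\overline}
\newcommand{\ti}{\tilde}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\op}{\operatorname}

\begin{document}

\title{Divergence of the Bergman kernel expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
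\maketitle

\begin{abstract}
We bound from below the growth of the Bergman kernel coefficients of an analytic K\"ahler manifold in terms of the critical points of Calabi's diastasis. We deduce that the expansion diverges factorially for every algebraic metric of a non-rational manifold, and for every algebraic metric of the projective space except the Fubini-Study ones. This proves the conjectures of Lu-Tian and Ramadanov for the circular domains defined by a bihomogeneous polynomial.
\end{abstract}

\section{Introduction}

By the work of Tian \cite{Ti}, Catlin \cite{Cat} and Zelditch \cite{Ze}, the Bergman kernel of the powers of a positive line bundle has a complete asymptotic expansion. When the metric is analytic, Rouby-Sj\"ostrand-Vu Ngoc \cite{RSV} and Deleporte \cite{Del} proved that its coefficients grow at most factorially, see also \cite{Ch}, \cite{HX}, \cite{DHS}. This bound is the source of the exponentially small remainders in the analytic Berezin-Toeplitz calculus.

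The part of the coefficients which is linear in the curvature suggests that the bound is sharp \cite{Xu}. For a given metric however, the nonlinear terms may cancel it, and they do so for homogeneous metrics, whose expansion is a polynomial. On the projective space, even the statement that the expansion terminates only for the Fubini-Study metrics is a conjecture of Lu and Tian \cite{LT}.

Our purpose is twofold. We first exhibit a geometric mechanism which forces factorial divergence. We then show that, with few exceptions, this mechanism operates for all the metrics coming from projective geometry.

Let $M$ be a compact connected complex manifold of dimension $n\geqslant 1$, and $L$, $L'$ two holomorphic line bundles with analytic Hermitian metrics. Assume that $L$ is positive, with K\"ahler form $\om$. On the diagonal, the Bergman kernel of $L^k\otimes L'$ satisfies
\begin{gather}\label{eq:expansion}
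\Pi_k(x,\con x)=\Bigl(\frac{k}{2\pi}\Bigr)^n\sum_{\ell=0}^{N}k^{-\ell}\rho_\ell(x)+\bigo(k^{n-N-1}),\qquad\forall N,
\end{gather}
with $\rho_0=1$. Introduce the Borel transform of this series and its radius of convergence $R$,
\begin{gather}\label{eq:borel}
\hat\rho(x,t)=\sum_{\ell=0}^\infty\rho_\ell(x)\frac{t^\ell}{\ell!},\qquad
\frac1R=\limsup_{\ell\to\infty}\Bigl(\frac{\sup_M|\rho_\ell|}{\ell!}\Bigr)^{1/\ell}.
\end{gather}
The results quoted above say that $R>0$. We say that the expansion {\em diverges factorially} if $R<\infty$. In this case, for almost every $x$ there is $c>0$ such that $|\rho_\ell(x)|\geqslant c^\ell\ell!$ for infinitely many $\ell$, cf. Lemma \ref{lem:small}. So $R=\infty$ is a much weaker condition than convergence.

The metric of $L$ determines a holomorphic section $E$ of $L\boxtimes\con L$ near the diagonal of $M\times\con M$. Calabi's {\em diastasis} \cite{Cal} is the function
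$$D_x(z)=-\log|E(z,\con x)|^2 .$$
It has a non-degenerate minimum at $z=x$. We call the metric {\em algebraic} if some power $E^m$, $m\geqslant1$, extends holomorphically to $M\times\con M$, cf. \cite{CD}. The metrics induced by projective embeddings are algebraic, so algebraic metrics are dense in the space of all positive metrics \cite{Ti}. For an algebraic metric, $D_x$ is defined on the complement of the hypersurface $H_x=\{z/\;E^m(z,\con x)=0\}$.

We denote by $K$ the canonical bundle, with the metric induced by $\om$.

\begin{thm}\label{th:algebraic}
Assume that the metric of $L$ is algebraic and that $L'$ is trivial or equal to $K$. If the expansion \eqref{eq:expansion} does not diverge factorially, then the following holds.
\begin{enumerate}
\item For every $x\in M$, $x$ is the only critical point of $D_x$, and $M\setminus H_x$ is diffeomorphic to $\R^{2n}$.
\item $M$ is a rational variety.
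\item If $M$ is a projective space or a curve, then $(M,\om)$ is isomorphic to $\PP^n$ with a multiple of the Fubini-Study form.
\item If $M$ is a hypersurface of $\PP^{n+1}$ with the induced metric, then it is a hyperplane or is unitarily equivalent to the quadric $\sum z_j^2=0$.
\end{enumerate}
\end{thm}

For instance, the expansion diverges factorially for every projective embedding of an abelian variety, a Calabi-Yau manifold or a manifold of general type. The metrics in assertions 3 and 4 are homogeneous, so these two classifications are complete.

The terminating case has a meaning in several complex variables. Consider the unit disc bundle of $L^*$. If its Szeg\H{o} kernel, for the contact volume form, has no logarithmic singularity, then $\rho_\ell=0$ for $\ell>n$ and $L'$ trivial \cite[Theorem 2.3]{LT}. If its Bergman kernel has no logarithmic singularity, then $\rho_\ell=0$ for $\ell>n+1$ and $L'=K$ \cite[Theorem 1.12]{EXX1}. Here, having no logarithmic singularity means that the coefficient of the logarithm vanishes to infinite order on the boundary.

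\begin{cor}\label{cor:LT}
Let $P(z,\con z)$ be a real polynomial on $\C^{n+1}$, homogeneous of bidegree $(d,d)$ with $d\geqslant1$, and positive away from the origin. Assume that $\Om=\{P<1\}$ is strongly pseudoconvex. If the Szeg\H{o} kernel or the Bergman kernel of $\Om$ has no logarithmic singularity, then $\Om$ is the image of the unit ball by a linear map.
\end{cor}

For these domains, this is the conjecture of Lu-Tian \cite{LT} in the Szeg\H{o} case and the conjecture of Ramadanov \cite{Ra} in the Bergman case.

Theorem \ref{th:algebraic} follows from an inequality for arbitrary analytic metrics. Set $F=K\otimes(L')^{-1}$. As for $L$, the metric of $F$ determines a holomorphic section $E_F$ of $F\boxtimes\con F$ near the diagonal. Trivializing $\con F_x$ by a unit vector, we view $\be_x=E_F(\cdot,\con x)$ as a section of $F$ near $x$.

\begin{thm}\label{th:main}
Let $x\in M$, and let $W$ be a connected open neighborhood of $x$ to which $D_x$ extends analytically and $\be_x$ extends holomorphically. Let $s>0$. Assume that the connected component of $x$ in $\{z\in W/\;D_x(z)\leqslant s\}$ is compact and contains a critical point of $D_x$ different from $x$. Then $R\leqslant s$, that is
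$$\limsup_{\ell\to\infty}\Bigl(\frac{\sup_M|\rho_\ell|}{\ell!}\Bigr)^{1/\ell}\geqslant\frac1s .$$
\end{thm}

The critical point may be degenerate, and need not be isolated. Our last result shows that the factorial upper bound is sharp on every polarized manifold.

\begin{thm}\label{th:generic}
Assume that $L'$ is trivial or equal to $K$. There exists a positive algebraic metric $h_1$ on $L$ such that for every positive analytic metric $h_0$, the expansion of $h_0^{1-\tau}h_1^\tau$ diverges factorially for almost every $\tau\in[0,1]$.
\end{thm}

\begin{rmk} $ $
\begin{enumerate}
\item Lu and Tian \cite{LT} proved their conjecture for $n=1$ and for metrics close to the Fubini-Study metric. Local rigidity theorems near the compact Hermitian symmetric spaces were recently obtained by Loi-Palmieri-Zuddas \cite{LPZ} in the Szeg\H{o} case and by Lu-Shi \cite{LS} in the Bergman case. These results are perturbative and assume that some coefficients vanish. Theorem \ref{th:algebraic} assumes no smallness and no symmetry, and only restricts the growth of the coefficients.
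\item Terminating expansions are studied in \cite{EZ}, \cite{EXX1}, \cite{EXX2}. In particular, they occur for all compact locally homogeneous manifolds. So assertion 2 of Theorem \ref{th:algebraic} is false for general analytic metrics, flat tori being a counterexample.
\item We do not prove the conjecture of Lu-Tian for all metrics. The diastasis of a general analytic metric may become singular before it has a critical point, and Theorem \ref{th:main} then says nothing. We do not claim either that the bound $R\leqslant s$ is optimal.
\end{enumerate}
\end{rmk}

Let us describe the method. The Bergman symbol is defined by inverting an operator, so that $\rho_\ell$ is a sum of many terms with no evident sign, and we never estimate these terms. Instead we transpose the reproducing formula. This exchanges the kernel and the weight, and replaces $k$ by $-k$. In the new formula the kernel is explicit, and the unknown series appears only as a weight, evaluated at real points. Its Borel transform is the identity
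\begin{gather}\label{eq:intro_mean}
\int_{\{D_x<t\}}(\ga,\be_x)\,\hat\rho(z,D_x(z)-t)\,d\mu(z)=\frac{(2\pi t)^n}{n!}\,(\ga,\be_x)(x)
\end{gather}
for holomorphic sections $\ga$ of $F$, with $\mu$ the Liouville measure. It is exact and both sides are analytic in $t$. So it persists as long as $t<R$ and no critical point has been reached.

It remains to see that \eqref{eq:intro_mean} cannot hold all the way up to a critical level. Looking for a singularity in $t$ does not work: for a Morse point of even index, the left-hand side continues analytically from below. We use instead sections $\ga$ which concentrate at the critical point. After rescaling, we obtain a measure which annihilates holomorphic test functions. Because the gradient of $D_x$ is small, integrating by parts produces the antiholomorphic monomials as well, so the measure vanishes, which is absurd.

Several ingredients are borrowed. The formula for Laplace series that we use is the Kuranishi trick as in \cite{BBS}. Viewing the Bergman kernel as an inverse that can be transposed goes back to Kashiwara \cite{Ka}, and a related duality between star products appears in \cite{KS}. The test sections are built in the usual way from a Levi polynomial and $L^2$ estimates. Theorem \ref{th:generic} follows the dichotomy of P\'erez-Marco \cite{PM}.

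Section \ref{sec:symbolic} contains the transposed reproducing formula and Section \ref{sec:mean} the proof of \eqref{eq:intro_mean}. Theorem \ref{th:main} is proved in Section \ref{sec:critical}. In Section \ref{sec:algebraic}, we deduce Theorem \ref{th:algebraic} and Corollary \ref{cor:LT}. The appendix collects standard facts on the propagation of smallness and the proof of Theorem \ref{th:generic}.

\section{Symbolic calculus}\label{sec:symbolic}

\subsection{Complexification}

An analytic function $f$ on an open set of $M$ has a holomorphic extension $\ti f$ near the diagonal of $M\times\con M$, with $\ti f(z,\con z)=f(z)$. Choose holomorphic coordinates and holomorphic frames $\sigma$, $\sigma'$ of $L$, $L'$, and write $|\sigma|^2=e^{-\varphi}$, $|\sigma'|^2=e^{-\varphi'}$. Then $\om=i\partial\con\partial\varphi$, $E=e^{\ti\varphi}\sigma\otimes\con\sigma$ and
$$D_x(z)=\varphi(z)+\varphi(x)-\ti\varphi(z,\con x)-\ti\varphi(x,\con z).$$
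In particular $i\partial\con\partial D_x=\om$, and this remains true for any analytic extension of $D_x$ to a connected open set. The Liouville measure $\mu=\om^n/n!$ is
$$\mu=\delta\lambda,\qquad\text{with}\quad\delta=\det(\partial^2\varphi/\partial z_i\partial\con z_j),\quad\lambda=\textstyle\prod_j i\,dz_j\wedge d\con z_j .$$
The frame $f=(dz_1\wedge\dots\wedge dz_n)\otimes(\sigma')^{-1}$ of $F$ satisfies $|f|^2=e^{\varphi'}/\delta$. So
\begin{gather}\label{eq:b}
E_F=b\,f\otimes\con f,\qquad\be_x=b(x,\con x)^{-1/2}\,b(\cdot,\con x)\,f,\qquad\text{where}\quad b=e^{-\ti\varphi'}\ti\delta .
\end{gather}

We will use two facts from \cite{Ch}. The first one is \cite[Theorem 3.1]{Ch}: the $\rho_\ell$ extend holomorphically to a common neighborhood of the diagonal, on which
\begin{gather}\label{eq:upper}
|\ti\rho_\ell|\leqslant C^{\ell+1}\ell! .
\end{gather}
The second one is the reproducing formula \eqref{eq:repro} below.

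\subsection{Reproducing formula}

Let $u$ be a smooth function near $x$. By Laplace's method, the integral $(k/2\pi)^n\int e^{-kD_x}u\,\lambda$, over a small neighborhood of $x$, has an expansion in powers of $\hbar=1/k$. We denote this formal series by $I_x(u)$ and extend $I_x$ linearly to formal series in $\hbar$. Set $\rho(\hbar)=\sum\hbar^\ell\rho_\ell$.

By \cite[Sections 2.2 and 3]{Ch}, $\rho$ is the unit of a product $\star$, given by bidifferential operators, such that for analytic functions $g_1$, $g_2$,
$$(g_1\star g_2)(x)=I_x\bigl(e^{-\psi'(x,z)}\,\ti g_1(x,\con z)\,\ti g_2(z,\con x)\,\delta(z)\bigr).$$
Here $\psi'(x,z)=\varphi'(z)+\varphi'(x)-\ti\varphi'(z,\con x)-\ti\varphi'(x,\con z)$. Take $g_1=\rho$ and $g_2=e^{-\varphi'}\ga$ with $\ga$ a holomorphic function near $x$. We obtain
\begin{gather}\label{eq:repro}
I_x\bigl(a(x,\con z;\hbar)\,b(z,\con z)\,\ga(z)\bigr)=\ga(x),\qquad\text{where}\quad a=e^{\ti\varphi'}\ti\rho .
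\end{gather}

To transpose this identity, we need an explicit expression for $I_x$. Let $x,z$ be close to a point $x_0$ and $y,y_0$ close to $\con x_0$. Set
$$\theta=\int_0^1\bigl((\partial_1\ti\varphi)(x+\tau(z-x),y)-(\partial_1\ti\varphi)(x+\tau(z-x),y_0)\bigr)\,d\tau\ \in\C^n,$$
where $\partial_1$ is the gradient in the first group of variables. The map $\theta$ is symmetric in $(x,z)$ and vanishes for $y=y_0$. Furthermore
\begin{gather}\label{eq:kuranishi}
(z-x)\cdot\theta=D_x(z)\qquad\text{when } y=\con z,\ y_0=\con x .
\end{gather}
Since $\partial\theta/\partial y$ is invertible, we can solve $y=Y(x,z,y_0,\theta)$. Set $J=\det(\partial Y/\partial\theta)$. Both $Y$ and $J$ are holomorphic and symmetric in $(x,z)$.

\begin{lm}\label{lem:laplace}
If $u(z,y)$ is holomorphic near $(x,\con x)$, then with $y_0=\con x$,
$$I_x\bigl(u(z,\con z)\bigr)=\sum_{\al\in\N^n}\frac{\hbar^{|\al|}}{\al!}\,\partial_z^\al\partial_\theta^\al\bigl(u(z,Y)J\bigr)\Big|_{z=x,\,\theta=0}.$$
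\end{lm}

\begin{proof}
In the coordinates $(z,\theta)$, the Laplace integral is the integral of the closed form
$$\Bigl(\frac k{2\pi}\Bigr)^ne^{-k(z-x)\cdot\theta}\,u(z,Y)\,J\,\prod_ji\,dz_j\wedge d\theta_j$$
over a graph $\theta=\theta(z)$. By \eqref{eq:kuranishi}, $\op{Re}(z-x)\cdot\theta\geqslant c|z-x|^2$ on this graph, for some $c>0$. Such an inequality holds along the linear homotopy to the graph $\theta=\con{z-x}$. By Stokes' formula, the integrals over the two graphs differ by an exponentially small term. On the second graph, the formula follows by computing Gaussian moments.
\end{proof}

\subsection{Duality}

\begin{prop}\label{prop:dual}
For any $x\in M$ and any holomorphic section $\ga$ of $F$ near $x$, we have
$$I_x\bigl((\ga,\be_x)\,\rho(-\hbar)\,\delta\bigr)=(\ga,\be_x)(x).$$
\end{prop}

\begin{proof}
For two formal series $a_1$, $a_2$ with coefficients holomorphic near $(x_0,\con x_0)$, define
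$$(P_{a_1,a_2}\ga)(x)=\sum_\al\frac{\hbar^{|\al|}}{\al!}\,\partial_z^\al\partial_\theta^\al\bigl(a_1(x,Y)\,a_2(z,Y)\,J\,\ga(z)\bigr)\Big|_{z=x,\,\theta=0}.$$
This is a formal series of differential operators in $x$, with coefficients holomorphic in $(x,y_0)$. By \eqref{eq:repro} and Lemma \ref{lem:laplace}, the coefficients of $P_{a,b}-\op{id}$ vanish for $y_0=\con x$. Hence they vanish identically, and $P_{a,b}=\op{id}$ for each fixed $y_0$.

For any holomorphic function $c(x,z)$, the formal transpose of the operator $\ga\mapsto\partial_z^\al(c(x,z)\ga(z))|_{z=x}$ is
$$\ga\mapsto(-1)^{|\al|}\partial_z^\al\bigl(c(z,x)\ga(z)\bigr)\big|_{z=x}.$$
Indeed, this is clear when $c(x,z)=c_1(x)c_2(z)$, and both operators depend linearly on a finite jet of $c$. Since $Y$ and $J$ are symmetric in $(x,z)$, transposing the equality $P_{a,b}=\op{id}$ gives
$$\sum_\al\frac{(-\hbar)^{|\al|}}{\al!}\,\partial_z^\al\partial_\theta^\al\bigl(b(x,Y)\,a(z,Y;\hbar)\,J\,\ga(z)\bigr)\Big|_{z=x,\,\theta=0}=\ga(x).$$
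Replace $\hbar$ by $-\hbar$, set $y_0=\con x$ and apply Lemma \ref{lem:laplace} again. We get
$$I_x\bigl(b(x,\con z)\,e^{\varphi'(z)}\rho(z;-\hbar)\,\ga(z)\bigr)=\ga(x).$$
By \eqref{eq:b}, this is the announced identity for the section $\ga f$, multiplied by $b(x,\con x)^{1/2}$.
\end{proof}

\section{Mean value formula}\label{sec:mean}

In this section and the next one, we fix $x$ and $W$ as in Theorem \ref{th:main}, and write $D=D_x$, $\be=\be_x$. By \eqref{eq:upper} and the first part of Lemma \ref{lem:small}, $\hat\rho$ is analytic on $M\times(-R,R)$.

\begin{prop}\label{prop:mean}
Let $0<c<R$ and let $V$ be the connected component of $x$ in $\{D<c\}$. Assume that $V$ is relatively compact in $W$ and contains no critical point of $D$ except $x$. Set $V_t=V\cap\{D<t\}$. Then for any holomorphic section $\ga$ of $F$ on $V$ and any $0\leqslant t<c$,
\begin{gather}\label{eq:mean}
\int_{V_t}(\ga,\be)\,\hat\rho(z,D(z)-t)\,d\mu(z)=\frac{(2\pi t)^n}{n!}\,(\ga,\be)(x).
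\end{gather}
\end{prop}

\begin{proof}
We have $D=c$ on $\partial V$, and the minimum of $D$ on $\con V$ is reached at a critical point. So $D>0$ on $V\setminus\{x\}$, and $D:V\to[0,c)$ is proper. Let $G(t)$ be the left-hand side of \eqref{eq:mean}.

The function $G$ is analytic on $(0,c)$. Indeed, near a level $t_1\in(0,c)$, the flow of the analytic vector field $\nabla D/|\nabla D|^2$ identifies $V$ with the product of a compact analytic manifold $\Sigma$ and an interval, $D$ being the second coordinate. For $t_0$ slightly smaller than $t_1$, $G(t)$ is the sum of an integral over $V_{t_0}$ and an integral over $\Sigma\times[t_0,t]$. Both have analytic integrands, so both are analytic in $t$ near $t_1$.

The function $G$ is also analytic at $0$. By the analytic Morse lemma, $D=|w|^2$ in suitable real coordinates $w\in\R^{2n}$. So $G(t)=t^n\int_{|w|<1}g(\sqrt t\,w,t)\,dw$ with $g$ analytic, and the odd powers of $\sqrt t$ integrate to zero.

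It suffices therefore to compute the Taylor series of $G$ at $0$. For small $t_0>0$, Fubini's theorem gives
$$\int_0^{t_0}e^{-kt}G(t)\,dt=\int_{V_{t_0}}e^{-kD}(\ga,\be)\Bigl(\int_0^{t_0-D}e^{-k\tau}\hat\rho(z,-\tau)\,d\tau\Bigr)d\mu .$$
The complement of $V_{t_0/2}$ gives an exponentially small contribution. Uniformly on $V_{t_0/2}$, the inner integral has the asymptotic expansion $k^{-1}\rho(-1/k)$. By Proposition \ref{prop:dual},
$$\int_0^{t_0}e^{-kt}G(t)\,dt=(2\pi)^nk^{-n-1}(\ga,\be)(x)+\bigo(k^{-\infty}).$$
By Watson's lemma, the Taylor series of $G$ is the right-hand side of \eqref{eq:mean}.
\end{proof}

As an illustration, take the round sphere with $\varphi=\log(1+|z|^2)$, $L'$ trivial, $x=0$ and $\ga=\be=dz$. Then $\hat\rho=1+t$, and \eqref{eq:mean} reduces to $\int_0^te^{\tau}(1+\tau-t)\,d\tau=t$.

We will use the formula in an integrated form. Assume that $\ga$ is holomorphic near $\con V$, and integrate \eqref{eq:mean} $N\geqslant1$ times in $t$, from $0$ up to $c$. We get
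\begin{gather}\label{eq:integrated}
\int_V(\ga,\be)\,(c-D)^N\,w_N\,d\mu=\frac{(2\pi)^nN!\,c^{n+N}}{(n+N)!}\,(\ga,\be)(x),
\end{gather}
where
$$w_N=\sum_{\ell\geqslant0}(-1)^\ell\rho_\ell\,\frac{N!}{(N+\ell)!}\,(c-D)^\ell .$$
Since $c<R$ and $\rho_0=1$, we have $w_N=1+\bigo(c-D)$ uniformly on $V$. This is the only property of $w_N$ needed in the sequel.

\section{Critical points of the diastasis}\label{sec:critical}

\subsection{The first critical level}

Assume the hypotheses of Theorem \ref{th:main}. For $t\geqslant0$, let $C_t$ be the connected component of $x$ in $\{D\leqslant t\}$. Let $c$ be the infimum of the $t$ such that $C_t$ contains a critical point different from $x$. Since $x$ is a non-degenerate minimum, $0<c\leqslant s$. Let $V$ be the connected component of $x$ in $\{D<c\}$.

\begin{lm}\label{lem:first} $ $
\begin{enumerate}
\item $\con V$ is compact, $V$ contains no critical point except $x$, and $\partial V$ contains a critical point.
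\item For small $\ep>0$, the connected component $U_\ep$ of $x$ in $\{D<c+\ep\}$ is a Stein neighborhood of $\con V$, relatively compact in $W$.
\end{enumerate}
\end{lm}

\begin{proof}
We have $\con V\subset C_c\subset C_s$, which is compact. Each point of $V$ is joined to $x$ by a path in $V$, so it belongs to some $C_t$ with $t<c$. Hence $x$ is the only critical point in $V$.

Suppose that $\partial V$ has no critical point. Then $\con V$ is open and closed in $\{D\leqslant c\}$, so $\con V=C_c$, and consequently $c<s$. As $t$ decreases to $c$, the compact connected sets $C_t$ decrease to $C_c$. The critical points different from $x$ form a closed set, which thus misses $C_t$ for $t$ close to $c$. This contradicts the definition of $c$.

Being a compact component of the closed set $\{D\leqslant c\}$, $C_c$ has a compact neighborhood in $W$ on whose boundary $D>c$. This neighborhood contains $U_\ep$ for small $\ep$. Finally $(c+\ep-D)^{-1}$ is a strictly plurisubharmonic exhaustion of $U_\ep$, so $U_\ep$ is Stein.
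\end{proof}

Let $p\in\partial V$ be a critical point. Choose holomorphic coordinates centered at $p$ in which $\partial^2D/\partial z_i\partial\con z_j(p)=\delta_{ij}$. When $p$ is degenerate, $V$ may be very thin near $p$. For this reason we will rescale at well chosen points of $V$ rather than at $p$.

\begin{lm}\label{lem:points}
There is a sequence $z_\nu\in V$ converging to $p$ such that, with $\eta_\nu=(c-D(z_\nu))^{1/2}$, we have $|\nabla D(z_\nu)|=\bigo(\eta_\nu)$.
\end{lm}

\begin{proof}
Choose $A,r>0$ such that $|c-D(z)|\leqslant A^2|z|^2$ for $|z|\leqslant r$. Let $z'\in V$ with $|z'|<r/2$, and let $z''$ be a maximum point of
$$g(z)=(c-D(z))^{1/2}-2A|z-z'|$$
on $\con V\cap\{|z|\leqslant r\}$. We have $g(z'')\geqslant g(z')>0$. So $z''\in V$ and $2A|z''-z'|<A|z''|$, which gives $|z''|<2|z'|<r$. Hence $z''$ is an interior maximum, and the gradient of $(c-D)^{1/2}$ at $z''$ has norm at most $2A$. We conclude by letting $z'$ tend to $p$.
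\end{proof}

\subsection{Rescaling}

Introduce the Levi polynomial of $D$ at $z_\nu$,
$$\ell_\nu(u)=\sum_j\frac{\partial D}{\partial z_j}(z_\nu)\,u_j+\frac12\sum_{i,j}\frac{\partial^2D}{\partial z_i\partial z_j}(z_\nu)\,u_iu_j .$$
By Taylor's formula, there is $r>0$ such that for large $\nu$ and $|u|\leqslant r$,
\begin{gather}\label{eq:levi}
2\op{Re}\ell_\nu(u)\leqslant D(z_\nu+u)-c+\eta_\nu^2-\tfrac12|u|^2 .
\end{gather}
We take $r$ so small that the ball $\{|z|\leqslant2r\}$ lies in $W$ and in the coordinate chart, does not contain $x$, and carries a holomorphic frame $f$ of $F$.

Set $u=\eta_\nu v$. By Lemma \ref{lem:points}, the polynomials $q_\nu(v)=\eta_\nu^{-2}\ell_\nu(\eta_\nu v)$ have bounded coefficients. Passing to a subsequence, they converge to a holomorphic polynomial $q$. Then, locally uniformly on $\C^n$,
\begin{gather}\label{eq:Q}
Q_\nu(v):=\eta_\nu^{-2}\bigl(D(z_\nu+\eta_\nu v)-c\bigr)\ \longrightarrow\ Q(v):=-1+2\op{Re}q(v)+|v|^2 .
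\end{gather}
Let $\Om_\nu=\{v/\;|\eta_\nu v|<r,\ z_\nu+\eta_\nu v\in V\}$. By \eqref{eq:levi} and Lemma \ref{lem:points}, we have on $\Om_\nu$
\begin{gather}\label{eq:domination}
|e^{q_\nu(v)}|^2\leqslant e^{1-|v|^2/2},\qquad0<-Q_\nu(v)\leqslant C(1+|v|)^2,
\end{gather}
with $C$ independent of $\nu$.

Two points in the same component of $\{Q<0\}$ are joined by a path on which $Q_\nu<0$ for large $\nu$. Since $V$ is a component of $\{D<c\}$, for large $\nu$ either both points belong to $\Om_\nu$ or neither does. So, passing to a further subsequence, there is a union $\Om$ of components of $\{Q<0\}$ such that the indicator function of $\Om_\nu$ converges to that of $\Om$ at each point of $\{Q<0\}$. Observe that $0\in\Om$.

We also have to rescale $\be$, which may vanish at $p$. Write $\be=gf$. Since $W$ is connected and $\be(x)\neq0$, $g$ has a finite vanishing order $m\geqslant0$ at $p$. Set
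$$\kappa_\nu=\max_{|\al|\leqslant m}\eta_\nu^{|\al|}\,|\partial^\al g(z_\nu)| .$$
Then $\kappa_\nu\geqslant\eta_\nu^m/C$. By Taylor's formula, along a subsequence,
\begin{gather}\label{eq:B}
\kappa_\nu^{-1}g(z_\nu+\eta_\nu v)\longrightarrow B(v),\qquad|\kappa_\nu^{-1}g(z_\nu+\eta_\nu v)|\leqslant C(1+|v|)^{m+1}\quad\text{on }\Om_\nu,
\end{gather}
where $B$ is a non-zero holomorphic polynomial.

\begin{lm}\label{lem:limit}
Assume that $c<R$. Then for any holomorphic polynomial $P$ and any integer $N\geqslant1$,
$$\int_\Om P\,e^{q}\,\con B\,Q^N\,\lambda=0 .$$
\end{lm}

\begin{proof}
Fix $\ep\leqslant r^2/32$ as in Lemma \ref{lem:first}. Let $\chi(u)$ be a smooth function supported in $\{|u|<r\}$ and equal to $1$ on $\{|u|\leqslant r/2\}$. Define a smooth section of $F$ by
$$\ga_\nu^0(z_\nu+u)=\chi(u)\,P(u/\eta_\nu)\,e^{\ell_\nu(u)/\eta_\nu^2}\,f .$$
Its $\con\partial$ is supported in $\{r/2\leqslant|u|\leqslant r\}$. On the intersection of this set with $U_\ep$, \eqref{eq:levi} gives $2\op{Re}\ell_\nu\leqslant-r^2/16$ for large $\nu$. So $\con\partial\ga_\nu^0=\bigo(e^{-1/(C\eta_\nu^2)})$ on $U_\ep$.

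The manifold $U_\ep$ is Stein and $D$ is bounded on it. If $A$ is a large constant, multiplying the metric of $F\otimes K^{-1}$ by $e^{-AD}$ makes its curvature larger than $\om$. By the $L^2$ estimates for $\con\partial$ \cite[Chapter VIII, Theorem 6.1]{Dem}, there is a holomorphic section $\ga_\nu$ of $F$ on $U_\ep$ such that
$$\|\ga_\nu-\ga_\nu^0\|_{L^2(U_\ep)}=\bigo(e^{-1/(C\eta_\nu^2)}).$$
As $\ga_\nu^0$ vanishes on a fixed neighborhood of $x$, $\ga_\nu(x)$ is exponentially small as well. By Lemma \ref{lem:first} and the assumption $c<R$, we may apply \eqref{eq:integrated} to $\ga_\nu$. This gives
$$\int_V(\ga_\nu^0,\be)\,(c-D)^Nw_N\,d\mu=\bigo(e^{-1/(C\eta_\nu^2)}).$$

Divide by $\kappa_\nu\eta_\nu^{2n+2N}$, which is bounded below by a power of $\eta_\nu$, and set $z=z_\nu+\eta_\nu v$. We obtain that
$$\int_{\Om_\nu}\chi(\eta_\nu v)\,P(v)\,e^{q_\nu(v)}\;\con{\kappa_\nu^{-1}g(z)}\;(-Q_\nu(v))^N\,\bigl(w_N|f|^2\delta\bigr)(z)\,\lambda\ \longrightarrow\ 0 .$$
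By \eqref{eq:domination} and \eqref{eq:B}, the integrand is dominated by a fixed Gaussian. At a point $v$ with $Q(v)\geqslant0$, the integrand extended by zero outside $\Om_\nu$ tends to zero, because $N\geqslant1$. At a point of $\Om$, the factor $w_N|f|^2\delta$ tends to $(|f|^2\delta)(p)>0$. The result follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

We prove that $R\leqslant c$. Assume on the contrary that $c<R$. For a holomorphic polynomial $P$, a multi-index $\al$ and $N\geqslant1$, set
$$\mathcal M_N(P,\al)=\int_\Om P\,e^{q}\,\con v^\al\,\con B\,Q^N\,\lambda .$$
These integrals converge since $|e^q|^2\leqslant e^{1-|v|^2}$ on $\Om$. We claim that they all vanish. For $\al=0$, this is Lemma \ref{lem:limit}.

Assume that the claim holds for some $\al$, for all $P$ and $N$. Since $Q=0$ on $\partial\Om$, the function $Pe^q\con v^\al\con BQ^{N+1}$, extended by zero outside $\Om$, is of class $\mathcal C^1$. It decays rapidly together with its first derivatives. So the integral of its derivative with respect to $v_j$ is zero. By \eqref{eq:Q}, $\partial_{v_j}Q=\partial_{v_j}q+\con v_j$. Hence
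$$0=\mathcal M_{N+1}(\partial_{v_j}P+P\,\partial_{v_j}q,\al)+(N+1)\bigl(\mathcal M_N(P\,\partial_{v_j}q,\al)+\mathcal M_N(P,\al+e_j)\bigr),$$
where $(e_j)$ is the canonical basis. So $\mathcal M_N(P,\al+e_j)=0$, and the claim follows by induction.

Taking $N=1$, we see that the function $1_\Om\,e^q\,\con B\,Q$ is orthogonal to all polynomials in $v$ and $\con v$. It has Gaussian decay, so its Fourier transform is an entire function with vanishing Taylor series. Therefore it vanishes almost everywhere. But $\Om$ is a neighborhood of $0$, $Q(0)=-1$ and $B$ is a non-zero polynomial. This contradiction proves that $R\leqslant c\leqslant s$. \qed

\begin{rmk}
Consider on $\PP^1$ the metric of $\bigo(2)$ given by $e^\varphi=1+a|z|^2+|z|^4$ with $a>2$, and let $L'$ be trivial. For $x=1$, the function $D_x$ is invariant under $z\mapsto1/z$, so $-1$ is a critical point. On the unit circle,
$$D_x(e^{i\vartheta})=2\log\frac{a+2}{a+2\cos\vartheta},$$
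which increases from $\vartheta=0$ to $\vartheta=\pi$. So Theorem \ref{th:main} gives $R\leqslant2\log\frac{a+2}{a-2}$. This bound tends to infinity as $a\to2$, which is the round metric.
\end{rmk}

\section{Algebraic metrics}\label{sec:algebraic}

\begin{proof}[Proof of Theorem \ref{th:algebraic}]
By assumption $R=\infty$. Let $m$ be such that $E^m$ is holomorphic on $M\times\con M$.

1. Set $W=M\setminus H_x$, which is connected. The function $D_x=-\frac1m\log|E^m(\cdot,\con x)|^2$ is analytic on $W$ and tends to $+\infty$ along $H_x$. So its sublevel sets are compact.

The section $\be_x$ also extends to $W$. Indeed, if $L'=K$, then $F$ is trivial and $\be_x$ is constant. If $L'$ is trivial, then by \eqref{eq:b}, $E_F$ is the determinant of the matrix $\frac1m\partial_{z_i}\partial_{y_j}\log E^m(z,y)$, which is holomorphic wherever $E^m\neq0$.

Suppose that $D_x$ has a critical point different from $x$, and join it to $x$ by a path in $W$. The hypotheses of Theorem \ref{th:main} hold with $s$ the maximum of $D_x$ on this path, which contradicts $R=\infty$. So $D_x$ is an exhaustion of $W$ whose only critical point is a non-degenerate minimum. By Morse theory, $W$ is diffeomorphic to $\R^{2n}$.

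2. Let $U\subset M$ be a non-empty Zariski open set over which $L$ and $T^*M$ are algebraically trivial. In these trivializations, define
$$\xi(z,y)=\tfrac1m\,\partial_z\log E^m(z,y)\in\C^n,\qquad\Phi(z,y)=(z,\xi(z,y)).$$
Then $\Phi$ is a morphism from $X=\{(z,y)\in U\times\con M/\;E^m(z,y)\neq0\}$ to $U\times\C^n$. Both varieties are irreducible of dimension $2n$. Since $\om$ is non-degenerate, $\Phi$ is a local biholomorphism at the points $(z,\con z)$. So it is dominant, and its fibers have the same finite cardinality $d=\deg\Phi$ over a dense Zariski open set.

Now $\partial_zD_x(z)=\xi(z,\con z)-\xi(z,\con x)$. By the first assertion, the fiber of $\Phi$ over $\Phi(z,\con z)$ is thus reduced to $(z,\con z)$. The points $\Phi(z,\con z)$ form a maximally totally real submanifold, which is not contained in any proper algebraic subset. So $d=1$. Hence for general $z$, the map $\xi(z,\cdot)$ is birational from $\con M$ to $\C^n$. Conjugating, $M$ is rational.

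3. If $M$ is a curve, then $M=\PP^1$ by the second assertion. So assume that $M=\PP^n$. Then $E^m$ is a polynomial $\mathcal P(z,\con x)$ on $\C^{n+1}\times\con{\C^{n+1}}$, homogeneous of some bidegree $(d,d)$ and positive on the diagonal away from $0$.

If the irreducible components of $H_x$ have degrees $d_1,\dots,d_r$, then
$$H_1(\PP^n\setminus H_x,\Z)=\Z^r/\Z(d_1,\dots,d_r).$$
This group is trivial by the first assertion, so $H_x$ is a hyperplane. Thus for every $x$, $\mathcal P(\cdot,\con x)$ is the $d$-th power of a linear form. By Hermitian symmetry, the same holds in the second variable.

Near a non-zero point of the diagonal, consider the branch of $\mathcal P^{1/d}$ which is positive on the diagonal. It is linear in $z$ and in $\con x$, so it is a Hermitian form $\mathcal P_0$, and $\mathcal P=\mathcal P_0^d$ everywhere. The form $\mathcal P_0(z,\con z)$ is positive at one point and does not vanish for $z\neq0$, so it is positive definite. Hence $\om$ is a multiple of the Fubini-Study form of $\mathcal P_0$.

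4. Let $d\geqslant2$ be the degree of $M$. Here $H_x$ is the hyperplane section $M\cap x^\perp$. Since the Gauss map of $M$ is finite, $H_x$ is a hypersurface of degree $d$ in $\PP^n$ with isolated singularities. Let $\tau$ be the sum of their Milnor numbers. By B\'ezout's theorem, $\tau\leqslant(d-1)^n$. By \cite[Chapter 5]{Di},
$$\chi(M\setminus H_x)=1+(-1)^n\bigl((d-1)^{n+1}-\tau\bigr).$$
This Euler characteristic is $1$ by the first assertion. So $d=2$ and $\tau=1$, that is, $M$ is a quadric and $x^\perp$ is tangent to $M$ for every $x\in M$.

In suitable unitary coordinates, $M=\{\sum a_jz_j^2=0\}$ with all $a_j>0$. The tangency condition says that $\sum a_jx_j^2=0$ implies $\sum a_j^{-1}x_j^2=0$. So the $a_j$ are all equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LT}]
The function $P^{1/d}$ is the squared norm of a metric on $\bigo(-1)\to\PP^n$, whose unit circle bundle is $\partial\Om$. The dual metric on $L=\bigo(1)$ is algebraic. It is positive because $\Om$ is strongly pseudoconvex.

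The vanishing of the logarithmic singularity depends only on the boundary. So by the results of \cite{LT} and \cite{EXX1} recalled in the introduction, the expansion \eqref{eq:expansion} terminates, with $L'$ trivial in the Szeg\H{o} case and $L'=K$ in the Bergman case. In particular $R=\infty$. By the proof of assertion 3 above, $P$ is the $d$-th power of a positive definite Hermitian form.
\end{proof}

\section{Appendix}

The first part contains two standard consequences of the two-constants theorem. In the second part we apply a similar principle to a parameter of the metric.

\subsection{Propagation of smallness}

\begin{lm}\label{lem:small}
Let $(f_\ell)$ be analytic functions on $M$, with holomorphic extensions satisfying $|\ti f_\ell|\leqslant C^{\ell+1}$ on a common neighborhood of the diagonal. Set $1/R=\limsup(\sup_M|f_\ell|)^{1/\ell}$.
\begin{enumerate}
\item For any $0<r<R$, we have $\ti f_\ell=\bigo(r^{-\ell})$ uniformly on a neighborhood of the diagonal.
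\item If $R<\infty$, then $\limsup|f_\ell(x)|^{1/\ell}>0$ for almost every $x\in M$.
\end{enumerate}
\end{lm}

\begin{proof}
1. Use holomorphic coordinates of $M\times\con M$ in which the diagonal is $\R^{2n}$. For real vectors $a$, $b$ with $b\neq0$ small, apply the two-constants theorem to $\zeta\mapsto\ti f_\ell(a+\zeta b/|b|)$ on an upper half-disc of fixed radius. We get
$$|\ti f_\ell(a+ib)|\leqslant\bigl(\sup\nolimits_M|f_\ell|\bigr)^{1-C'|b|}\,C^{(\ell+1)C'|b|},$$
with $C'$ independent of $\ell$. This gives the result for $|b|$ small enough.

2. Otherwise, by Egorov's theorem, $|f_\ell|^{1/\ell}\to0$ uniformly on a compact set $A\subset M$ of positive measure. Such a set is not pluripolar in $M\times\con M$. By the two-constants theorem for the relative extremal function \cite[Chapter 4]{Kl}, there is $\vartheta>0$ such that
$$\sup\nolimits_M|f_\ell|\leqslant\bigl(\sup\nolimits_A|f_\ell|\bigr)^\vartheta\,C^{(\ell+1)(1-\vartheta)}.$$
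So $R=\infty$.
\end{proof}

By \eqref{eq:upper}, the lemma applies to $f_\ell=\rho_\ell/\ell!$.

\subsection{Segments of metrics}

\begin{proof}[Proof of Theorem \ref{th:generic}]
Choose $m\geqslant2$ such that $L^m$ is very ample, a section $\sigma$ of $L^m$ with smooth zero divisor, and a point $x$ with $\sigma(x)\neq0$. Choose a scalar product on $H^0(M,L^m)$ for which $\sigma$ is orthogonal to the sections vanishing at $x$. Let $h_1$ be the $m$-th root of the corresponding Fubini-Study metric. Then $E^m(\cdot,\con x)$ is a multiple of $\sigma$.

The $m$-th roots of $\sigma$ in $L$ form a covering of $M\setminus H_x$, with non-trivial monodromy around $H_x$. So $M\setminus H_x$ is not simply connected. By Theorem \ref{th:algebraic}, the expansion of $h_1$ diverges factorially.

Let $\rho_\ell^\tau$ be the coefficients of the metric $h_0^{1-\tau}h_1^\tau$, whose K\"ahler form is $\om_\tau=(1-\tau)\om_0+\tau\om_1$. By \cite[Theorem 1.1]{Lu} and \cite[Proposition 5.1]{EXX1}, $\rho_\ell$ is a universal polynomial in the curvature and its covariant derivatives, and it has weight $\ell$ by scaling. Expand it in coordinates. Each monomial involves $2\ell$ derivatives of the metric in total, so it has at most $2\ell$ differentiated factors and at most $3\ell$ entries of the inverse metric. Consequently, at each point of $M$,
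$$p_\ell(\tau)=(\om_\tau^n/\om_0^n)^{3\ell}\,\rho_\ell^\tau/\ell!$$
is a polynomial in $\tau$ of degree at most $3n\ell$.

Suppose that $R=\infty$ for a set of parameters of positive measure. The ratio $\om_\tau^n/\om_0^n$ is bounded above and below. So by Egorov's theorem, $(\sup_M|p_\ell(\tau)|)^{1/\ell}\to0$ uniformly on a set $A\subset[0,1]$ of measure $|A|>0$. By the Remez inequality,
$$|p_\ell(1)|\leqslant(4/|A|)^{3n\ell}\sup\nolimits_A|p_\ell|$$
at each point of $M$. Hence $R=\infty$ for $h_1$, a contradiction.
\end{proof}

\end{document}
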